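\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\av}[1]{\langle #1\rangle_l}

\begin{document}

\title{Pointwise Variation of the Multilinear Ergodic Averages Defined by Any Number of Commuting $L^p$-Isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a pointwise variational inequality for the multiple ergodic averages of $k$ commuting measure-preserving transformations, for every $k$. It holds on sigma-finite measure spaces, for Lebesgue space isometries, and throughout the open H\"older range, with a finite variation exponent. For functions bounded by one on a probability space, the averages make at most $(\theta\delta)^{-C(k)}$ jumps of size $\theta$ outside a set of measure $\delta$. Almost everywhere convergence, a continuous variable version and a multilinear return times theorem follow. The proof uses no Fourier analysis.
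\end{abstract}

\section{Introduction}

Let $(\Omega,\mu)$ be a sigma-finite measure space, and let $L^0(\mu)$ consist of its complex measurable functions modulo null sets. Call a linear bijection $U$ of $L^0(\mu)$ \emph{admissible} if $U$ and $U^{-1}$ preserve a.e.\ convergence of sequences and $U$ restricts to a surjective isometry of $L^p(\mu)$ for each $0<p\le\infty$. This is the class studied by Berkson and Demeter \cite{BD}. It includes composition with any invertible measure-preserving transformation.

\begin{definition}
For admissible $U_1,\dots,U_k$ and $f=(f_1,\dots,f_k)$, put
\[
A_Nf=\frac1N\sum_{h=0}^{N-1}\prod_{j=1}^kU_j^hf_j .
\]
The $\varrho$-variation of a sequence $(a_N)$ is
\[
V^\varrho(a_N)=\sup_{N_0<N_1<\cdots}\Big(\sum_s|a_{N_{s+1}}-a_{N_s}|^\varrho\Big)^{1/\varrho}.
\]
We write $\mathcal N_\theta(a_N)$ for the largest number of pairs $N_1<N_1'\le N_2<N_2'\le\cdots$ with $|a_{N_s}-a_{N_s'}|>\theta$. Such pairs are called $\theta$-jumps.
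\end{definition}

Bourgain \cite{Bou} proved a.e.\ convergence for the pair $T,T^{-1}$. Demeter \cite{Dem} reproved this by an oscillation inequality, which was carried over to infinite measure and to isometries in \cite{BD}. The following quantitative form is due to Do, Oberlin and Palsson \cite{DOP} for large $\varrho$, and to Becker and Durcik \cite{BeD} as stated.

\begin{theorem}\label{old}
Let $U_1,U_2$ be composition with an invertible measure-preserving transformation and with its inverse. If $1<p_1,p_2<\infty$, $1/p=1/p_1+1/p_2\le1$ and $\varrho>2$, then $\|V^\varrho(A_Nf)\|_p\le C\|f_1\|_{p_1}\|f_2\|_{p_2}$.
\end{theorem}

For $k$ commuting transformations, Tao \cite{Tao} proved convergence in norm; see also Walsh \cite{Wal}. Estimates for the norm-variation, where the times $N_s$ may not depend on the point, were proved in \cite{DKST} for $k=2$ and in \cite{vD} for all $k$. Pointwise convergence has been shown for distal systems \cite{DS}, for consecutive powers of a mixing transformation \cite{OA1}, and for polynomial iterates of distinct degrees \cite{KMPWW}. For $k=2$ there is also a pointwise variational estimate for the related triangular Hilbert transform \cite{OA2}. Our main result is a pointwise variational estimate for every $k$.

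\begin{theorem}\label{main}
Let $U_1,\dots,U_k$ be commuting admissible operators, and suppose that
\begin{equation}\label{holder}
1<p_1,\dots,p_k<\infty,\qquad \frac1p=\frac1{p_1}+\dots+\frac1{p_k}<1 .
\end{equation}
There are finite $\varrho$ and $C$, depending only on $p_1,\dots,p_k$, such that
\[
\big\|V^\varrho(A_Nf)\big\|_{L^p(\mu)}\le C\prod_{j=1}^k\|f_j\|_{L^{p_j}(\mu)} .
\]
\end{theorem}

The proof is completed in \S\ref{s5}. We record one consequence now.

\begin{corollary}
Let $T_1,\dots,T_k$ be commuting invertible measure-preserving transformations of an arbitrary measure space. If $f_j\in L^{p_j}$, $1\le p_j<\infty$ and $\sum_j1/p_j\le1$, then $N^{-1}\sum_{h<N}\prod_jf_j(T_j^h\omega)$ converges for almost every $\omega$.
\end{corollary}

\begin{proof}
The translates of the supports of the $f_j$ form a sigma-finite invariant set, outside which the averages vanish. On this set Theorem \ref{main}, with all exponents $2k$, gives convergence for bounded functions with supports of finite measure. H\"older's inequality gives
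\begin{equation}\label{maxl}
\sup_N|A_Nf|\le\prod_j\big(M_j|f_j|^{p_j}\big)^{1/p_j},
\end{equation}
where $M_j$ is the ergodic maximal operator of $T_j$. Since $M_j$ is of weak type $(1,1)$, the general case follows by density.
\end{proof}

\begin{remark}
Our exponent $\varrho$ is large, and we do not reach the range $\varrho>2$ of Theorem \ref{old}. Nor do we treat the multilinear analogue of the Hilbert averages of \cite{BD}.
\end{remark}

The proof rests on an inverse theorem which holds at all scales at once (Theorem \ref{inv}). At most points, a large average forces a prescribed one of the functions to correlate with a member of a short list of simpler functions. Sampling at every scale gives a long list. We show that a list of length $R$ for one function yields a list of length polynomial in $\log R$ for another. The reason is that a function can be modelled by a few members of its list, which take only $O(\log R)$ bits to name, and such names can be resampled at a cost polynomial in the number of bits. Iteration removes the dependence on the number of scales, with bounds of tower type. A bounded number of further iterations makes the bounds polynomial.

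Several ingredients come from elsewhere. The models are built by the energy increment method of \cite{FK,TTV}, here with Huber's loss function. The induction over faces follows \cite{Tao}, and the leave-one-out argument is the sample compression bound of \cite{LW}. A related way of removing the number of scales from an estimate appears in \cite{AG}.

In \S\ref{s2} we set up a finite model. In \S\ref{s3} we prove the resampling theorem, and in \S\ref{s4} the inverse theorem. The jump estimates are derived and transferred in \S\ref{s5}, and \S\ref{s6} treats flows.

We write $[r]=\{1,\dots,r\}$ and $\hat\jmath=[r]\setminus\{j\}$. The positive constants $C,c$ may change from line to line and, unless otherwise indicated, depend only on $k$. The parameters $\theta,\delta,\epsilon$ lie in $(0,1/2]$.

\section{Background Items}\label{s2}

By Lamperti's theorem, in the form given in \cite[\S2]{BD}, an admissible operator can be written $Uf=h\,\Phi f$. Here $|h|=1$, and $\Phi$ is an algebra automorphism which preserves distribution functions and commutes with moduli, powers and finite suprema. We shall need this only in \S\ref{s5}. Until then we work in the following model.

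A \emph{frame} of order $r$ and depth $n$ consists of an integer $t_0$ and disjoint nonempty sets $\Sigma_1,\dots,\Sigma_r\subseteq[k]$. Its sample space is the product of the integer intervals $[0,16^\sigma2^n)$, $\sigma\in\bigcup\Sigma_j$, with uniform probability $\PP$. We write $x=(x_1,\dots,x_r)$, where $x_j$ collects the coordinates indexed by $\Sigma_j$. Let $t=t(x)$ be $t_0$ plus the sum of all the coordinates.

For a \emph{level} $l\in\{0,\dots,n\}$, the box $B_l(x)\ni x$ is the product of dyadic intervals of lengths $16^\sigma2^{n-l}$. The level is \emph{central} at $x$ if each coordinate lies in the middle half of its interval. The \emph{windows} of level $l$ are the dyadic intervals of length $2^{n-l}$, and $J_l(x)$ is the window containing $t(x)$. The set $t(B_l(x))$ meets at most $C$ windows.

For $e\subseteq[r]$, let $\F_l^e$ be generated by $x_e=(x_j)_{j\in e}$ and $B_l(x)$. An \emph{$e$-object} is a random quantity $v$ with a \emph{birth time} $\beta\in\{0,\dots,n,\infty\}$, such that $\{\beta=l,\ v=v_0\}\in\F^e_l$ for all $l$ and $v_0$. An object formed from others is born when all of them are. We use three kinds.
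\begin{itemize}
\item An \emph{$e$-label} is an $e$-object with values in a prescribed finite set.
\item An \emph{$e$-function} is an $e$-object whose values are real functions on $\mathbb Z$, bounded by $1$ unless otherwise stated.
\item A \emph{$d$-test} is a product of $\pm1$-valued $e$-functions with $e\subsetneq d$.
\end{itemize}

If $H$ is born by level $l$ and $l$ is central at $x$, let $\av H$ be the mean of $H$ over $J_l(x)$. Otherwise put $\av H=0$. For an $e$-function $H$ with $e\ne[r]$, born by a central level $l$, and for $J=J_l(x)$, we have
\begin{equation}\label{unif}
\E\big[1_J(t)H(t)\mid\F_l^e\big](x)=16^{-\sigma}\av H ,
\end{equation}
where $\sigma\le k$ is the largest index of a coordinate outside $x_e$. Indeed, the other free coordinates and the position in $J$ together vary by less than $16^\sigma2^{n-l}/4$. So $t$ takes each value in $J$ with the same conditional probability.

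Let $G$ be a $d$-function and $W$ a product of functions. A list $\mathcal D$ of $d$-tests is \emph{$(\theta,\epsilon,\delta)$-adequate} for $(G,W)$ if, outside a set of probability $\delta$, for all levels $l$,
\[
|\av{GW}|>\theta\quad\Longrightarrow\quad\max_{w\in\mathcal D}|\av{Gw}|>\epsilon .
\]
We call $(G,W)$ a \emph{pair of order $r$} if $d=\hat\imath$ for some $i$ and $W=\prod_{j\ne i}W_j$, where $W_j$ is a $\hat\jmath$-function.

\begin{theorem}\label{inv}
There is $C_0=C_0(k)$ such that every pair, in a frame of any depth, has a $(\theta,\theta^{C_0},\delta)$-adequate list of size at most $(\theta\delta)^{-C_0}$.
\end{theorem}

This is trivial for order $1$, where $W=1$. It is proved by induction on the order in \S\ref{s4}, where the inductive hypothesis is used in the following form.

\begin{lemma}\label{freeze}
Assume Theorem \ref{inv} for orders below $r$. Let $G$ be a $d$-function and $W$ a product of $e$-functions with $e\not\supseteq d$. The conclusion of Theorem \ref{inv} holds for $(G,W)$ in each of the following cases:
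\begin{enumerate}
\item[(i)] $|d|\le r-2$;
\item[(ii)] $d=\hat\jmath$ with $j\neq1$, no factor has $e=\hat1$, and the factors with $e\subset d$ are $\pm1$-valued.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d'=d$ in case (i) and $d'=d\setminus\{1\}$ in case (ii). In case (ii), move the factors with $e\subset d$ into $G$, and afterwards into the tests. Every remaining factor of $W$ omits an element of $d'$. Fix $x_{d\setminus d'}$ and merge the variables outside $d$ into one. On each slice we obtain a pair of order $|d'|+1<r$, and central levels remain central. The $s$-th tests of all the slices together form a $d$-test.
\end{proof}

In the next two lemmas, stopping times take values in $\{0,\dots,n,\infty\}$.

\begin{lemma}\label{blocks}
Let $\beta_j$ be an $\F^{e_j}$-stopping time for $j\le N$, let $b\subseteq\bigcap e_j$, and let $0<\tau<1$. There are $\F^b$-stopping times $\pi_1<\pi_2<\cdots$, the last equal to $n$, whose expected number is at most $1+N/\tau$ and which have these properties.
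\begin{enumerate}
\item[(a)] Suppose $N\ge2$ and $b=\bigcap e_j$. Outside a set of probability $(1+N/\tau)(2^k\tau)^{N/(N-1)}$, if all $\beta_j$ are finite then some $\pi_p$ lies in $[\min\beta_j,\max\beta_j]$.
\item[(b)] Suppose $N=1$ and $e_1=b\cup\{i\}$ with $i\notin b$. Let $\beta'$ be the first $\pi_p\ge\beta_1$. Then $\PP(\beta_1<l\le\beta'\mid\F_l^{\hat\imath})\le2^k\tau$ for all $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\pi_0=-1$. Let $\pi_p$ be the first $l>\pi_{p-1}$ such that $\PP(\pi_{p-1}<\beta_j\le l\mid\F^b_l)>\tau$ for some $j$, or $n$ if there is none. The events $\{\pi_{p-1}<\beta_j\le\pi_p\}$ are disjoint in $p$, which bounds the expected number. An atom of $\F_{l-1}^b$ splits into at most $2^k$ equal atoms of $\F_l^b$. Hence
\begin{equation}\label{sparse}
\PP(\pi_{p-1}<\beta_j<l\mid\F^b_l)\le2^k\tau\qquad(\pi_{p-1}<l\le\pi_p).
\end{equation}
For (b), the event in question depends only on $x_b$, $x_i$ and $B_l$. Conditioning on $\F_l^{\hat\imath}$ therefore gives the same value as conditioning on $\F_l^b$.

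For (a), work on an atom of $\F^b_{\pi_p}$. The free variables are independent, and each is involved in at most $N-1$ of the events $\{\pi_{p-1}<\beta_j<\pi_p\}$. Finner's form of H\"older's inequality \cite{Fin} bounds the probability of their intersection by the product of their probabilities, raised to the power $1/(N-1)$. Apply \eqref{sparse} and sum over $p$.
\end{proof}

\begin{lemma}\label{post}
Let $Z$ take at most $R$ values, and let $\mathcal G_l\subseteq\mathcal G_l'$ be filtrations. Put $q_l(\zeta)=\PP(Z=\zeta\mid\mathcal G_l)$, and define $q'_l$ likewise. For $K\ge1$,
\begin{gather*}
\E\sum_\zeta\max_lq_l(\zeta)\le1+\log R,\qquad
\PP\Big(\min_lq_l(Z)<\frac1{KR}\Big)\le\frac1K,\\
\PP\big(q'_{l'}(Z)<q_l(Z)/K\text{ for some }l\le l'\big)\le\frac{1+\log R}{K}.
\end{gather*}
\end{lemma}

\begin{proof}
Put $P_\zeta=\PP(Z=\zeta)$. Doob's inequality gives $\E\max_lq_l(\zeta)\le P_\zeta(1+\log(1/P_\zeta))$, and summation proves the first bound.

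For the third, let $l'$ be the first level at which $q'_{l'}(\zeta)<K^{-1}\max_{l\le l'}q_l(\zeta)$. By optional stopping, the probability that $l'$ exists and $Z=\zeta$ is at most $K^{-1}\E\max_lq_l(\zeta)$. Now sum over $\zeta$. The second bound follows by stopping in the same way.
\end{proof}

\section{Resampling of Labels}\label{s3}

Fix a frame and $i\in[r]$. Write $u=x_i$, let $I_l$ be the corresponding side of $B_l$, and put $e^+=e\cup\{i\}$. A \emph{target} is a sequence of $\F_l^{\hat\imath}$-measurable random sets $\mathcal T_l$. A \emph{switch} is a level at which $\mathcal T_l\ne\mathcal T_{l-1}$. A tuple of labels \emph{hits} the target if, at some level $l$, it has been born and belongs to $\mathcal T_l$.

The next theorem removes the dependence of labels on $u$, and creates no dependence on any other variable.

\begin{theorem}\label{core}
Let $\mathcal E$ be a family of subsets of $\hat\imath$. Let $z=(z_e)_{e\in\mathcal E}$, where $z_e$ is an $e^+$-label, have at most $R\ge3$ possible values. There is a randomly chosen tuple $\tilde z$, with $\tilde z_e$ an $e$-label, such that
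\[
\PP(z\text{ hits})\le\delta+(\delta^{-1}\log R)^C\,\PP(\tilde z\text{ hits})
\]
for every target with at most $R$ switches in expectation. The law of $\tilde z$ does not depend on the target.
\end{theorem}

\begin{proof}
Adding trivial labels, we may assume that $\mathcal E$ is closed under taking subsets. We induct on its size, the empty family being trivial. Call a number \emph{moderate} if it is at most $(\delta^{-1}\log R)^C$.

Without reference to the target, we shall choose the following at random:
\begin{itemize}
\item a maximal $e\in\mathcal E$;
\item labels $z'$, indexed by $\mathcal E\setminus\{e\}$, which include the old ones;
\item an $e$-label $\gamma(y)$ for each value $y$ of those labels of $z'$ which are attached to proper subsets of $e$.
\end{itemize}
Let $\mathcal T_l'$ consist of the values of $z'$ for which $\gamma(y)$ is born by level $l$ and completes the old labels to a member of $\mathcal T_l$. We shall arrange that
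\begin{equation}\label{step}
\PP(z\text{ hits }\mathcal T)\le\delta/2+L\,\PP(z'\text{ hits }\mathcal T'),
\end{equation}
where $L$ and the logarithm of the number of values of $z'$ are moderate.

This suffices. The target $\mathcal T'$ has at most one additional switch for each $y$. So we may apply the inductive hypothesis to $z'$ with $\delta/2L$, and put $\tilde z_e=\gamma(\tilde y)$, which is an $e$-label. There are at most $2^k$ such steps.

\emph{Step 1: rounding.} Given an $e'^+$-label, apply Lemma \ref{blocks}(b) to its birth time $\beta$, with $b=e'$. Postpone the birth to $\beta'=\pi_p$, and adjoin $p$ to the value. A hit can be lost only if a switch occurs in $(\beta,\beta']$, which has probability at most $2^k\tau R$. We also leave the label unborn when $p$ is very large. With an error $\delta'$ in the probability of a hit, this \emph{rounding} multiplies the number of values by at most $(R/\delta')^C$.

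A rounded label is \emph{scheduled}: for each value there is an $\F^{e'}$-stopping time at which the label is born whenever it has that value. We round all the labels, with total error $\delta/8$.

\emph{Step 2: an old label.} Suppose that $\mathcal E$ has at least two maximal members, and let $b$ be the intersection of all its maximal members. The other case is treated at the end. For maximal $e$, let $\beta_e$ be the level by which all $z_{e'}$ with $e'\subseteq e$ are born.

By Lemma \ref{blocks}(a) and Markov's inequality, there are $N_0\le\delta^{-C}$ stopping times for $\F^{b^+}$ with the following property. Outside probability $\delta/8$, if all labels are born, one of these times lies between the smallest and the largest $\beta_e$. Choose one such time $\sigma$ and one maximal $e$ at random. At the price of a factor $CN_0$, we need only treat hits at levels $l\ge\sigma\ge\beta_e$. Each further error will be at most $\delta_1=c\delta/N_0$.

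Round the trivial label born at $\sigma$. This gives a $b^+$-label $p$, born at an $\F^b$-stopping time $\pi_p$. It remains to treat hits at levels $l\ge\pi_p\ge\beta_e$.

Let $S$ be the tuple of the old labels on proper subsets of $e$, and put $o=\hat\imath\setminus e$. Divide the set where $p$ is born and $\beta_e\le\pi_p$ into \emph{cells}, according to $x_e$, $p$, $S$ and the box $B=B_{\pi_p}$. In a cell, $u$ ranges over some set $A$, the variable $x_o$ is independent of $u$ and uniform on the side $B_o$, and $Z=z_e$ is a function of $u$ alone.

For $\xi\in B_o$ and $l\ge\pi_p$, let $Y_l(\xi)$ record the labels $z_{e'}$, $e'\not\subseteq e$, at the point $(u,x_e,\xi)$. Those not yet born are recorded as blanks. Let $l(\xi)$ be the first level $\ge\pi_p$ at which $z$ hits at that point.

\emph{Step 3: one more sample says little about $Z$.} Fix a cell, and take independent uniform $\xi^1,\dots,\xi^m\in B_o$. Put
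\[
q_{a,l}(\zeta)=\PP\big(Z=\zeta\mid I_l,Y_l(\xi^1),\dots,Y_l(\xi^a)\big),
\]
where $u$ is uniform on $A$. The conditioning increases with $a$ and, since the labels are scheduled, with $l$. Let $R_1$ bound the number of values after rounding, and let $K=Cm^2\delta_1^{-1}\log R_1$. By Lemma \ref{post}, outside probability $\delta_1/2$,
\begin{equation}\label{mono}
q_{a,l}(Z)\ge\frac1{KR_1},\qquad q_{a',l'}(Z)\ge\frac{q_{a,l}(Z)}K\qquad(a\le a',\ l\le l').
\end{equation}
Write $l_a=l(\xi^a)$. Call $a$ \emph{bad} if $l_a<\infty$ and $q_{a,l_a}(Z)>2Kq_{a-1,l_a}(Z)$.

If $a<a'$ are bad and $l_a\le l_{a'}$, then \eqref{mono} gives $q_{a',l_{a'}}(Z)>2q_{a,l_a}(Z)$. Thus a nondecreasing subsequence of $(l_a)$ with bad indices has length at most $C\log(KR_1)$. The bad indices therefore split into that many strictly decreasing subsequences.

Given $u$, the $l_a$ are independent and identically distributed. A strictly decreasing subsequence of length $h$ exists with probability at most $\binom mh/h!$, so the longest has expected length $O(\sqrt m)$. Consequently there is a moderate $m$ for which a uniformly chosen $a\in[m]$ is bad with probability at most $\delta_1$.

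Choose such an $a$, and choose points $\xi^1,\dots,\xi^{a-1}$ in every box. The actual $x_o$ now plays the part of $\xi^a$. Write $\mathbf Y_l=(Y_l(\xi^1),\dots,Y_l(\xi^{a-1}))$. By Lemma \ref{post}, we may also assume, with error $\delta_1$, that
\[
\sum_\zeta\max_lq_{a-1,l}(\zeta)\le M:=(1+\log R_1)/\delta_1 .
\]

\emph{Step 4: the new labels.} For each $e'\not\subseteq e$, choose $h_{e'}\in\{0,\dots,m\}$ at random. Let $y_{e'}$ be the $e'$-part of $\mathbf Y_l$ at the first level $l\ge\pi_p$ at which it has at least $h_{e'}$ nonblank entries. This is a label for $((e'\cap e)\cup b)^+$. The set $(e'\cap e)\cup b$ is a proper subset of $e$, because it also lies in a different maximal member of $\mathcal E$. Let $z'$ consist of $p$, the $y_{e'}$, and the old labels other than $z_e$. Labels attached to the same set are merged.

For each $p$, $S$ and each pattern $Y$, put, for $l\ge\pi_p$,
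\[
q_l^Y(\zeta)=\PP(Z=\zeta\mid u\in A\cap I_l,\ \mathbf Y_l=Y),
\]
with the value $0$ if the condition is empty. This process is adapted to $\F^e$. As $l$ increases, allot to each $\zeta$ consecutive subintervals of $[0,\infty)$, whose lengths are the increments of $\max_{l'\le l}q_{l'}^Y(\zeta)$. Choose $\omega$ uniformly in $[0,M]$. Let $\gamma=\gamma(p,S,Y)$ be born, with value $\zeta$, when $\omega$ is allotted to $\zeta$. While the total allotted length is at most $M$,
\begin{equation}\label{draw}
\PP_\omega(\gamma=\zeta,\text{ born by level }l)\ge q^Y_l(\zeta)/M .
\end{equation}
Suppose $\mathbf Y_l=Y$ at the actual $u$. By scheduling, each earlier $q^Y_{l'}$ is either $0$ or $q_{a-1,l'}$. So by Step 3 the allotted length is at most $M$.

\emph{Step 5: comparison.} Fix the cell, $x_o$ and the sample points. Fix a value $\zeta$, a pattern $Y$ and a record $\zeta'$ without blanks. For a side $I$ of level $l\ge\pi_p$, put
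\[
C_I=\{u\in A\cap I:\ \mathbf Y_l=Y,\ Y_l(x_o)=\zeta'\}.
\]
Call $I$ \emph{favourable} if $C_I\ne\emptyset$, $(S,\zeta,\zeta')\in\mathcal T_l$, the length allotted by level $l$ is at most $M$, and $\PP(Z=\zeta\mid C_I)\le2Kq_l^Y(\zeta)$.

By scheduling, $C_{I'}\subseteq C_I$ whenever $I'\subseteq I$ and $C_I\neq\emptyset$. Hence the hits not yet discarded are covered by the sets $C_I\cap\{Z=\zeta\}$ with $I$ a maximal favourable side. For these sides, \eqref{draw} gives
\[
\PP(C_I\cap\{Z=\zeta\})\le2KM\,\PP(u\in C_I,\ \gamma=\zeta,\ \gamma\text{ born by level }l).
\]
Suppose that the $h_{e'}$ are the numbers of nonblank entries in the parts of $Y$. Then on $C_I$ the labels $y_{e'}$ are born by level $l$ and form $Y$. The events on the right are therefore disjoint for distinct $(\zeta,\zeta',Y,I)$, and on each of them $z'$ hits $\mathcal T'$. Summing, and paying $(m+1)^{|\mathcal E|}$ for the choice of the $h_{e'}$, we obtain \eqref{step}.

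If $\mathcal E$ has only one maximal member $e$, take $z'=S$ and omit Steps 2 and 3. Let $C_I$ be the set of $u\in I$ at which the labels on proper subsets of $e$ have been born and equal $S$. Let $q_l^S(\zeta)$ be the conditional probability on $C_I$ that $z_e$ has been born and equals $\zeta$. These processes are adapted to $\F^e$. Along the actual path they are dominated by the conditional probabilities of Lemma \ref{post}, for the filtration generated by $I_l$ and the labels on proper subsets born so far. Define $\gamma(S)$ as in Step 4. Step 5 then applies with $2K$ replaced by $1$, where a favourable side is required to have $q_l^S(\zeta)>0$.
\end{proof}

\section{Short Lists of Tests}\label{s4}

For $\lambda\ge8$, let $\psi(s)$ be the point of $[-\lambda,\lambda]$ nearest to $s$, and put $\Psi(s)=\int_0^s\psi$. Then
\begin{equation}\label{huber}
\Psi(s-v)\le\Psi(s)-\psi(s)v+v^2/2,\qquad|s-\psi(s)|\le\Psi(s)/\lambda .
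\end{equation}
The next lemma replaces one factor of a product by a test, multiplied by a resampled copy of a second factor.

\begin{lemma}\label{model}
Let $i\notin d\subset[r]$. Let $z=(z_j)$, with $z_j$ a $\hat\jmath$-label, have at most $R\ge3$ possible values $\zeta$. For each $\zeta$, let $W_\zeta$ be a product of functions, and let $P_\zeta,Q_\zeta$ be $d$-functions. Assume that $P_\zeta$ depends only on $\zeta_i$, and that $Q_\zeta$ is $\pm1$-valued and independent of $\zeta_i$.

Let $\epsilon\le\theta^2$ and $\Lambda\ge3$. Suppose that for all $d$-functions $G$, all $\zeta$ and all $\delta'$, there is a $(\theta^2/16,\epsilon,\delta')$-adequate list for $(G,W_\zeta)$ of size at most $\delta'^{-\Lambda}$.

Put $L=(\Lambda\log R/\epsilon\delta)^C$. Then there are:
\begin{itemize}
\item a union $\mathcal D$ of such lists and of $\{1\}$, with $\log|\mathcal D|\le L$;
\item at most $L$ $\hat\imath$-labels $w$ with values in $\mathcal D$;
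\item at most $L$ tuples $\tilde z=(\tilde z_j)_{j\ne i}$, where $\tilde z_j$ is an $(\hat\imath\setminus\{j\})$-label.
\end{itemize}
Outside probability $\delta$, whenever $|\av{P_zQ_zW_z}|>\theta$,
\begin{equation}\label{two}
\max_{w,\tilde z}|\av{wQ_{\tilde z}Q_zW_z}|>\epsilon^C,\qquad
\max_{w,\tilde z}|\av{P_z\,wQ_{\tilde z}}|>\epsilon^C .
\end{equation}
\end{lemma}

\begin{proof}
Put $\lambda=4/\theta$, $\eta=16^{-k-1}\epsilon$ and $m=\lceil\eta^{-2}\rceil$.

\emph{Selectors.} Let $H$ be a $d$-function, and take a list of $d$-tests containing $1$. A \emph{selector} $\phi$ born at level $l$ equals, on each window $J$ of that level, the signed born test $\pm w$ which maximizes $\E[\pm1_J(t)H(t)w(t)\mid\F_l^d]$. The first selector is born with $H$. A new one is born whenever it would increase $\E[H(t)\phi(t)\mid\F_l^d]$ by more than $\eta$.

This quantity lies in $[-1,1]$ and is a martingale between renewals. So from any stopping time the expected number of further renewals is at most $2/\eta$. Hence, outside probability $\delta'$, there are at most $C\eta^{-1}\log(1/\delta')$ selectors. By \eqref{unif}, the current one satisfies
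\begin{equation}\label{sel}
\av{H\phi}\ge\max_w|\av{Hw}|-16^k\eta .
\end{equation}

\emph{Forms.} For each $\zeta_i$, the form of depth $0$ is $g=0$. Given a form $g$ of depth less than $m$, and a tuple $\zeta$ with this $\zeta_i$, put
\[
H=\lambda^{-1}\psi(P_\zeta-g)\,Q_\zeta .
\]
Choose an adequate list for $(H,W_\zeta)$ with parameter $\delta'$, and adjoin $1$ to it. The \emph{$\zeta$-successors} of $g$ are the forms $g\pm\eta\phi Q_\zeta$, where $\phi$ is one of the first $U$ selectors for $H$. Forms are $d$-functions bounded by $m\eta$.

There are at most $N=(4RU)^{m+1}$ pairs $(g,\zeta)$. Take $\delta'=\delta/8N$ and $U=(\log R/\epsilon\delta)^C$, so that $U\ge C\eta^{-1}\log(1/\delta')$. Outside probability $\delta/4$, every list is adequate and no pair $(g,\zeta)$ needs more than $U$ selectors. Let $\mathcal D$ be the union of the lists. Then $\log|\mathcal D|\le L$.

\emph{The model.} Apply Theorem \ref{core} to $(z_j)_{j\ne i}$, with $\delta/32$ and with $CR\eta^{-4}$ in place of $R$. Let $\tilde z^1,\dots,\tilde z^s$ be independent copies of the resulting tuple, ordered at random.

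From the birth of $z_i$ and $P=P_z$ we maintain an $\F^{\hat\imath}$-adapted \emph{model} $g$. It assigns a born form to each window of the current level. It starts at $0$, and windows inherit their forms from their parents. Its potential is
\[
\Pi=\E\big[\Psi(P-g)(t)+\eta^2\,\mathrm{depth}(t)\mid\F_l^{\hat\imath}\big].
\]
A \emph{reset} replaces the forms on some windows by $0$. For a value $\zeta'$ of $(z_j)_{j\ne i}$, a \emph{$\zeta'$-move} replaces the forms on some windows by born $(z_i,\zeta')$-successors.

At each level we make changes for as long as a reset, or a move for a born $\tilde z^a$, lowers $\Pi$ by more than $\eta^2$. We prefer resets, then the earliest $\tilde z^a$, and make the best change of that kind, with a fixed rule for ties. The potential starts below $1$ and is a martingale between changes. So the expected number of changes is at most $\eta^{-2}$.

Let $X_l(\zeta')$ be the largest decrease obtainable by a $\zeta'$-move after the changes at level $l$. Between changes this is a submartingale with values in $[0,1]$. Place $\zeta'$ in the target when $X_l(\zeta')>2\eta^2$, and keep it there until $X_l(\zeta')\le\eta^2$ or the model changes. By the upcrossing inequality, the expected number of switches is at most $CR\eta^{-4}$.

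Suppose that a further independent copy $\tilde z^{s+1}$ hits this target. Then the construction with all $s+1$ copies uses $\tilde z^{s+1}$ at least once. For otherwise it would coincide with the present construction, and could not have stopped at the level of the hit. By symmetry this has probability at most $\eta^{-2}/(s+1)$.

Theorem \ref{core} now shows that, for some $s\le L$, the actual labels hit with probability at most $\delta/16$. We can therefore fix the copies so that, outside probability $\delta/2$, there are at most $C\eta^{-2}/\delta$ changes, and $X_l((z_j)_{j\ne i})\le2\eta^2$ at all levels after $z$ is born.

On any window of its level, the term added by a move is $\pm\eta wQ_{\tilde z^a}$ with $w\in\mathcal D$. Each of the first $C\eta^{-2}/\delta$ changes, together with one of the at most $C$ windows meeting $t(B_l)$, thus defines an $\hat\imath$-label $w$. These are the labels of the lemma.

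\emph{Conclusion.} Let $|\av{PQ_zW_z}|>\theta$ at a point outside the exceptional sets, and let $g$ be the form on $J_l(x)$. No reset is available, so \eqref{unif} gives
\begin{equation}\label{reset}
\av{\Psi(P-g)}+\eta^2\,\mathrm{depth}(g)\le\av{\Psi(P)}+16^k\eta^2<1 .
\end{equation}
In particular $g$ has depth less than $m$.

Let $H$ correspond to $(g,z)$, and let $\phi$ be its current selector. From $X_l\le2\eta^2$, \eqref{unif} and \eqref{huber} we get $|\av{H\phi}|\le(2\cdot16^k+2)\eta$. By \eqref{sel}, every test $w$ in the list for $H$ has $|\av{Hw}|\le\epsilon$. Adequacy then gives
\[
|\av{\psi(P-g)Q_zW_z}|\le\lambda\theta^2/16=\theta/4 .
\]
Also $\av{|P-g-\psi(P-g)|}\le\theta/4$, by \eqref{huber} and \eqref{reset}. Hence $|\av{gQ_zW_z}|\ge\theta/2$. On $J_l(x)$ the form $g$ is a sum of fewer than $m$ terms $\pm\eta wQ_{\tilde z^a}$. This proves the first part of \eqref{two}.

For the second part, note that
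\[
\Psi(P-g)\ge\Psi(P)-Pg+\int_0^{|g|}\min(v,1)\,dv .
\]
Since $\av{|g|}\ge\theta/2$, Jensen's inequality and \eqref{reset} give $\av{Pg}\ge\theta^2/8-16^k\eta^2\ge\theta^2/16$. Expand $g$ as before.
\end{proof}

In the rest of this section $r\ge2$, and Theorem \ref{inv} is assumed for smaller orders.

\begin{proposition}\label{short}
Let $\epsilon\le\theta^2$ and $\Lambda\ge3$. Suppose that, for every $\delta$, all pairs of order $r$ and depth $n$ have $(\theta^2/16,\epsilon,\delta)$-adequate lists of size at most $\delta^{-\Lambda}$. Then they have $(\theta,\epsilon^C,\delta)$-adequate lists of size at most $(\Lambda/\epsilon\delta)^C$.
\end{proposition}

\begin{proof}
By symmetry let $G$ be an $\hat r$-function. A \emph{system} consists of a $\hat\jmath$-label $z_j$ for each $j<r$, and of $e$-functions $w^{e,j}_{\zeta_j}$ for each $e\not\ni j$ and each value $\zeta_j$. Its product is
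\[
G\prod_{e,j}w^{e,j}_{z_j}.
\]
Initially the labels are trivial, $w^{\hat\jmath,j}=W_j$, and all other factors equal $1$. The factors with $|e|\le r-2$ will always be $\pm1$-valued.

We remove the factors $w^{d,i}$ with $r\in d$ one at a time, in order of decreasing $|d|$, beginning with $(\hat1,1)$. To remove $w^{d,i}$, apply Lemma \ref{model} with
\[
P_\zeta=w^{d,i}_{\zeta_i},\qquad Q_\zeta=\prod_{j\notin d\cup\{i,r\}}w^{d,j}_{\zeta_j},
\]
and with $W_\zeta$ the product of the remaining factors, including $G$. The adequate lists come from the hypothesis at the first step. At all later steps they come from Lemma \ref{freeze}.

Each choice of $(w,\tilde z)$ in the first part of \eqref{two} defines a new system. Adjoin $w$ to $z_i$ and $\tilde z_j$ to $z_j$. Replace $w^{d,i}$ by $1$, and $w^{d,j}_{z_j}$ by $w^{d,j}_{z_j}w^{d,j}_{\tilde z_j}$. The factors of the selected $d$-test are $e$-functions with $e\subsetneq d$, and we absorb them into the $w^{e,i}$. A factor once removed remains equal to $1$.

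In this step the number of systems is multiplied by at most $L^2$, the new value of $\log R$ is at most $CL$, and the threshold is replaced by a power of $\epsilon$. We divide the permitted exceptional probability among the systems. After at most $C$ steps, the number of systems and $\log R$ are both at most $(\Lambda/\epsilon\delta)^C$. Outside probability $\delta/2$, whenever $|\av{GW}|>\theta$, the product of some system has mean exceeding $\epsilon^C$ in modulus.

Such a product now has the form $GQ_z$, where $Q_\zeta=\prod w^{e,j}_{\zeta_j}$ and each $e$ omits both $j$ and $r$. Apply Lemma \ref{model} once more, with $i=r$, $d=\hat r$, $P=G$ and $W=1$. Here we may take $\mathcal D=\{1\}$. Each $w^{e,j}_{\tilde z_j}$ is an $(\hat r\setminus\{j\})$-function, so $Q_{\tilde z}$ is an $\hat r$-test. By the second part of \eqref{two}, these tests form the required list.
\end{proof}

Proposition \ref{short} weakens the correlation, so by itself it can be iterated only a bounded number of times. The next result restores the correlation. Call a quantity \emph{tame} if it is at most $\exp_h(C/\theta)$, where $\exp_h$ is the $h$-fold iterated exponential and $h$ depends only on $k$. We write $E$ for a tame quantity which may change from line to line.

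Each $W_j$ is within $\theta/4k$ of the mean of $O(k/\theta)$ sign functions $\mathrm{sgn}(W_j-s)$. There are therefore at most $\theta^{-C}$ products $W'$, with $\pm1$-valued factors, such that
\begin{equation}\label{sign}
\max_{W'}|\av{GW'}|\ge|\av{GW}|-\theta/4 .
\end{equation}

\begin{proposition}\label{restore}
Let $\Lambda\ge3$, and let $c$ be sufficiently small. Suppose that, for every $\delta$, all pairs of order $r$ and depth $n$ have $(c\theta,\theta^C,\delta)$-adequate lists of size at most $(\Lambda/\theta\delta)^C$. Then they have $(\theta,\theta/2,\delta)$-adequate lists of size at most $(\Lambda/\delta)^E$.
\end{proposition}

\begin{proof}
Again let $G$ be an $\hat r$-function. We consider products
\[
W=\prod_{j<r}\Gamma_j\big((\mathbf v_e)_{e\not\ni j}\big),
\]
where $\Gamma_j$ is a fixed $\pm1$-valued function and $\mathbf v_e$ is a vector of $M$ $\pm1$-valued $e$-functions. By \eqref{sign} we may begin with such products, with $M=1$. We eliminate the $\mathbf v_d$ with $r\in d$ in order of decreasing $|d|$, beginning with $\hat1$. Each elimination will lose at most $\eta=2^{-r-2}\theta$.

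Write $W=\sum_v1_{\{\mathbf v_d=v\}}W^v$, where $W^v$ does not involve $\mathbf v_d$. Each $W^v$ is a linear combination, with coefficients bounded by $1$, of the products $\chi$ of components of the other $\mathbf v_e$.

Let $\mathbf p=(p_v)$ be a probability vector of $d$-functions. Suppose that
\begin{equation}\label{fail}
\Big|\Big\langle G\Big(W-\sum_vp_vW^v\Big)\Big\rangle_l\Big|>\eta .
\end{equation}
Then, for some $v$ and $\chi$, the function $H=1_{\{\mathbf v_d=v\}}-p_v$ satisfies $|\av{HG\chi}|>2^{-M(2^r+1)}\eta$. An adequate list for $(H,G\chi)$ supplies a $d$-test $w$ with $|\av{Hw}|>\epsilon$, where $1/\epsilon$ is tame. For $d=\hat1$, where $M=1$, the list comes from the hypothesis. Otherwise it comes from Lemma \ref{freeze}.

Add $\pm\epsilon w$ to $p_v$, with the appropriate sign, and project onto the probability simplex. This lowers $\av{\sum_v(1_{\{\mathbf v_d=v\}}-p_v)^2}$ by at least $\epsilon^2$. Starting from the uniform vector, we therefore reach a vector for which \eqref{fail} is false in at most $2\epsilon^{-2}$ steps.

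All the vectors that can arise form a tree of this depth. We choose the lists one generation at a time, dividing the exceptional probability among the vertices. A generation of size $N$ is followed by one of size at most $(E\Lambda N/\delta)^C$. So the tree has at most $(\Lambda/\delta)^E$ vertices.

The final $\mathbf p$ is a function of at most $2\epsilon^{-2}$ tests. It is thus a convex combination of the indicator vectors of deterministic $\{\pm1\}^M$-valued functions of these tests. Substituting a suitable one of them for $\mathbf v_d$ lowers $|\av{GW}|$ by at most $\eta$, and the number of possible substitutions is tame. Append the factors of the tests to the $\mathbf v_e$ with $e\subsetneq d$. The form of $W$ is preserved, because $j\notin d$ implies $j\notin e$. The new $M$ is tame.

After fewer than $2^{r-1}$ eliminations we have at most $(\Lambda/\delta)^E$ products, and each is an $\hat r$-test. The total loss, including that in \eqref{sign}, is less than $\theta/2$.
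\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Let $\Lambda_n(\theta)$ be the least $\Lambda\ge3$ such that, for every $\delta$, all pairs of order $r$ and depth $n$ have $(\theta,\theta/2,\delta)$-adequate lists of size at most $\delta^{-\Lambda}$. We first claim that
\begin{equation}\label{trivial}
\Lambda_n(\theta)\le C\log\big((n+2)/\theta\big).
\end{equation}
Let $G$ be an $\hat\imath$-function, and let $W'$ be as in \eqref{sign}. Choose $N$ independent uniform points in every box. For each $l$ and $a\le N$, evaluate $W'$ with $x_i$ replaced by the $i$-th component of the $a$-th point of $B_l(x)$. Declare the result born at level $l$ if $W'$ has been born at that point by then, and never otherwise. This defines an $\hat\imath$-test.

Fix an atom of $\F_l^{\hat\imath}$ and a window. Let $\alpha$ be the proportion of $x_i$ for which $W'$ has been born and the mean of $GW'$ on this window exceeds $\theta/2$ in modulus. The probability that the actual $x_i$ has this property and no sample does is $\alpha(1-\alpha)^N\le1/N$. Summing over the levels, the windows and $W'$ proves \eqref{trivial}.

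Propositions \ref{short} and \ref{restore} together give
\[
\Lambda_n(\theta)\le E\log\Lambda_n(c\theta^2),
\]
with $E$ and $c$ independent of $n$. For sufficiently large $h$ and $C_1$, the function $\Theta(\theta)=\exp_h(C_1/\theta)$ satisfies $E\log\Theta(c\theta^2)\le\Theta(\theta)$. By \eqref{trivial}, $\Lambda_n\le\Theta$ for all sufficiently small $\theta$. The recursion extends this to every $\theta$. Thus $\Lambda_n\le\Theta$ for all $n$, where the height $h$ depends only on $k$.

It remains to lower the height. Suppose that, for all $\theta$ and $\delta$, there are $(\theta,\theta^C,\delta)$-adequate lists of size at most $\delta^{-\Lambda}$, with $\Lambda=\exp_h(\theta^{-C})$. Proposition \ref{short} gives lists of size at most $(\exp_h(\theta^{-C'})/\delta)^{C'}$, with correlation $\theta^{C'}$. If $h\ge1$, this is the same assertion with height $h-1$ and a larger constant. If $h=0$, it is the theorem. So $h+1$ applications finish the proof.
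\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

We first estimate jumps in a frame, and then transfer the estimate.

\begin{proposition}\label{framejump}
Let $F_j$ be a $\hat\jmath$-function for each $j\le r$. Outside probability $\delta$, the sequence $\av{\prod F_j}$ has at most $(\theta\delta)^{-C}$ $\theta$-jumps along the central levels at which all $F_j$ have been born.
\end{proposition}

\begin{proof}
Let $r=1$, and condition on the box in which $F_1$ is born. The law of $t$ is then at most $C$ times the uniform measure on a union of at most $C$ windows. On these windows the means of $F_1$ form a bounded dyadic martingale. So the expected number of jumps is at most $C\theta^{-2}$.

For $r\ge2$, put $P=F_r$, $W=\prod_{j<r}F_j$, $\lambda=16/\theta$ and $\eta=16^{-k-1}(\theta/16\lambda)^{C_0}$. Maintain a model $g$ for $P$, with the potential and resets of Lemma \ref{model}, but with the following simpler moves. After the $\nu$-th change the model is an $\hat r$-function $g_\nu$. Let $\mathcal D_\nu$ be the list given by Theorem \ref{inv} for $(\psi(P-g_\nu)/\lambda,W)$, with threshold $\theta/16\lambda$ and probability $\delta/4U$, where $U=\lceil4\eta^{-2}/\delta\rceil$. A move adds $\pm\eta w$ on some windows, with born tests $w\in\mathcal D_\nu$. A change is made whenever it lowers the potential by more than $\eta^2$.

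Outside probability $\delta/2$, there are fewer than $U$ changes and all the lists used are adequate. Then \eqref{unif}, \eqref{huber} and \eqref{reset} give $|\av{(P-g)W}|\le\theta/4$ at every level considered. Between changes, $g$ agrees on $J_l(x)$ with a fixed sum of at most $\eta^{-2}$ terms $\pm\eta w$.

Every $\theta$-jump which contains no change is therefore a $\theta\eta/2$-jump of $\av{wW}$ for some $w\in\bigcup_{\nu<U}\mathcal D_\nu$. There are at most $(\theta\delta)^{-C}$ such $w$. After $x_r$ is fixed, each $wW$ is a product of the same kind in a frame of order $r-1$. Induction and a union bound complete the proof.
\end{proof}

\begin{proposition}\label{jump}
Let $T_1,\dots,T_k$ be commuting invertible measure-preserving transformations of a probability space. Let the $f_j$ be real, with $|f_j|\le1_D$ for some set $D$. Then
\[
\mu\big\{\mathcal N_\theta(A_Nf)>(\theta\delta)^{-C}\big\}\le\delta\,\mu(D).
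\]
\end{proposition}

\begin{proof}
First let $D=\Omega$. Put $a_\omega(h)=\prod_jf_j(T_j^h\omega)$, and take the frame with $\Sigma_j=\{j\}$ and $t_0=0$. For fixed $\omega$, the function $y\mapsto f_j(T^xT_j^{y-t(x)}\omega)$ does not depend on $x_j$. So Proposition \ref{framejump} applies to the means of $a_{T^x\omega}$ over $J_l(x)-t(x)$. Since $T^x$ preserves $\mu$, we obtain the following.
\begin{quote}
$(*)$ For independent $\omega$ and $x$, outside probability $\delta$, the means of $a_\omega$ over $J_l(x)-t(x)$ have at most $(\theta\delta)^{-C}$ $\theta$-jumps along the central levels.
\end{quote}

Call $[b-2^j,b)$, with $0\le b\le2^j$, an \emph{arc}. Given $N$, put $b_0=N$ and $b_{s+1}=b_s-\mathrm{sgn}(b_s)2^{j_s}$, where $2^{j_s}$ is the least power of two that is at least $|b_s|$. We stop on reaching $0$. The $j_s$ strictly decrease, and the interval between $b_s$ and $b_{s+1}$ is an arc. Thus $1_{[0,N)}$ is a signed sum of indicators of arcs of total length at most $4N$. The arcs shorter than $\theta N/16$ have total length at most $\theta N/8$.

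It follows that a $\theta$-jump $(N,N')$ of $A_Nf(\omega)$ produces two arcs, with lengths in $[\theta N/16,2N']$, on which the means of $a_\omega$ differ by more than $\theta/16$. Such a jump also forces $N'\ge(1+\theta/2)N$.

Suppose that there are $J\ge\theta^{-C}$ jumps, and that $n$ is large. Keep a proportion $c\theta^2$ of them, so that their ranges of lengths exceed $C/\theta$ and are separated by factors $C/\theta$. For a further proportion $c\theta$ and a common number $\alpha$, one of the two means is at most $\alpha$ and the other is at least $\alpha+\theta/32$. Choosing low and high arcs alternately, we get $c\theta^3J$ successive pairs of arcs. Their lengths are separated by factors $C/\theta$, and the means in each pair differ by at least $\theta/32$.

Say that $x$ \emph{realizes} an arc of length $2^j$ if the level $l=n-j$ is central and $J_l(x)-t(x)$ is a translate of the arc by at most $\theta2^j/512$. This depends only on the residues of the $x_\sigma$ modulo $16^\sigma2^j$. Centrality is decided by the two leading digits of these residues, and the translate by $t(x)$ modulo $2^j$. So realization has probability at least $c\theta$, even given the residues relevant to the shorter arcs.

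Each pair is therefore realized with probability at least $c\theta^2$, and it then gives a $\theta/64$-jump in $(*)$. Consequently, with probability at least $c\theta^2$ there are at least $c\theta^5J$ such jumps. Apply $(*)$ with $\theta/64$ and $c\theta^2\delta$, and let $n\to\infty$. This proves the case $D=\Omega$.

In general we may assume $\mu(D)>0$. Put $M=\lfloor\theta/(16k^2\mu(D))\rfloor$. If $M=0$, the first case suffices. Otherwise let the $T_j$ act diagonally on $\Omega^M$, and let $\tilde f_j$ be the truncation to $[-1,1]$ of $\sum_af_j(\omega_a)$.

Call an index $a$ \emph{isolated} if all ergodic averages, under each $T_j$, of the indicator of
\[
\{\omega_{a'}\in D\text{ for some }a'\ne a\}
\]
are at most $\theta/8k$. This event is independent of $\omega_a$. By the maximal ergodic theorem its probability is at least $1/2$. On it, every $\theta$-jump of $A_Nf(\omega_a)$ is a $\theta/2$-jump of $A_N\tilde f$.

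If $A_Nf(\omega_a)$ has a $\theta$-jump, then some average of $1_D$ at $\omega_a$ exceeds $\theta/2$, so no other index is isolated. Hence, for $J\ge1$,
\[
\tfrac12M\,\mu\{\mathcal N_\theta(A_Nf)>J\}\le\mu^M\{\mathcal N_{\theta/2}(A_N\tilde f)>J\}.
\]
The first case, with $c\theta\delta$ in place of $\delta$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider first the coordinate shifts on $\mathbb Z^k$, and real $f_j$ with $|f_j|\le1_D$ for a finite set $D$. Embedding in large finite tori shows that Proposition \ref{jump} holds for counting measure. The maximal ergodic theorem also gives $|\{\mathcal N_\theta\ge1\}|\le2|D|/\theta$. Together these yield $\sum_x\mathcal N_\theta^{\,c}\le C\theta^{-2}|D|$ for some $c>0$.

Put $\varrho_0=3/c$. Then $V^{\varrho_0}\le C\sum_{\theta=2^{-s},\,s\ge1}\theta\,\mathcal N_\theta^{1/\varrho_0}$. Hence
\[
\|V^{\varrho_0}(A_Nf)\|_3\le C\sum_{\theta=2^{-s}}\theta^{1/3}|D|^{1/3}\le C|D|^{1/3}.
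\]
For $0<\vartheta<1$ we have
\[
V^{\varrho_0/\vartheta}\le(V^{\varrho_0})^\vartheta\Big(2\sup_N|A_Nf|\Big)^{1-\vartheta}.
\]
The maximal operator here is bounded for every tuple satisfying \eqref{holder}. This follows from \eqref{maxl} with the exponents $p_j/p$.

Let $|f_j|\le1_{D_j}$, and let $D_{j_*}$ be the largest of these sets. Define $s_j$ by
\[
\frac1{p_j}=\frac{1-\vartheta}{s_j}+\frac\vartheta3\,1_{\{j=j_*\}} .
\]
For small $\vartheta$ the $s_j$ satisfy \eqref{holder}. H\"older's inequality then gives
\[
\|V^{\varrho_0/\vartheta}(A_Nf)\|_p\le C\prod_j|D_j|^{1/p_j}.
\]
One $\vartheta$ works for all tuples near the given one. Linearize the variation. The multilinear Marcinkiewicz theorem \cite{GK} turns restricted estimates on a neighbourhood of a H\"older tuple into the strong estimate at that tuple. This proves the theorem on $\mathbb Z^k$, and complex functions follow by splitting into real and imaginary parts.

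Finally we transfer as in \cite{Cal,BD}. For $v\in\mathbb Z^k$, write $U^v=\prod U_j^{v_j}=h_v\Phi_v$. Let $V$ be the variation of $A_Nf$ over $N\le N_0$, and put $\varphi_j^\omega(v)=(U^vf_j)(\omega)$. Since
\[
\prod_j\varphi_j^\omega(v+he_j)=h_v^k(\omega)\,\Phi_v\Big(\prod_jU_j^hf_j\Big)(\omega),
\]
the corresponding variation for the $\varphi_j^\omega$ at $v$ equals $\Phi_vV(\omega)$.

Restrict the $\varphi^\omega_j$ to $[0,L+N_0)^k$, apply the result on $\mathbb Z^k$, and integrate in $\omega$. H\"older's inequality gives
\[
L^k\|V\|_p^p\le C(L+N_0)^k\prod_j\|f_j\|_{p_j}^p .
\]
Let $L\to\infty$, and then $N_0\to\infty$.
\end{proof}

\section{The Continuous Variable Counterpart of Theorem \ref{main}}\label{s6}

\begin{theorem}
Let $(T_j^s)_{s\in\mathbb R}$, $j\le k$, be commuting jointly measurable measure-preserving flows on a sigma-finite space. Under \eqref{holder}, the conclusion of Theorem \ref{main} holds for the variation over all real $\tau>0$ of
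\[
\frac1\tau\int_0^\tau\prod_jf_j(T_j^s\omega)\,ds .
\]
In particular, these averages converge a.e., both as $\tau\to\infty$ and as $\tau\to0$.
\end{theorem}

\begin{proof}
For $\tau=N\varepsilon$ the average equals $\int_0^1A_N(f_1\circ T_1^{\varepsilon s},\dots,f_k\circ T_k^{\varepsilon s})\,ds$, where $A_N$ is formed with the maps $T_j^\varepsilon$. Minkowski's inequality and Theorem \ref{main} bound the variation over $\tau\in\varepsilon\mathbb N$, uniformly in $\varepsilon$. Let $\varepsilon=2^{-m}\to0$, and use the continuity of the averages in $\tau$.
\end{proof}

Our last application uses the fact that the constants do not depend on the system.

\begin{example}[Return times]
Let $T_1,\dots,T_k$ be commuting invertible measure-preserving transformations of a probability space $\Omega$, and let $|f_j|\le1$. Almost every $\omega$ has the following property. For every $m$, every probability space $Y$ with commuting invertible measure-preserving $S_1,\dots,S_m$, and all bounded $g_i$, the averages
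\[
\frac1N\sum_{h<N}\prod_{j=1}^kf_j(T_j^h\omega)\prod_{i=1}^mg_i(S_i^hy)
\]
have finite $\varrho$-variation for almost every $y$, and hence converge. Here $\varrho$ depends only on $k+m$.

To see this, fix $m$ and $N_0$. Let $v_{N_0}(\omega)$ be the supremum, over all such systems with $|g_i|\le1$, of the $L^1(Y)$ norm of the variation over $N\le N_0$. Sampling along orbits shows that, up to an error which tends to $0$ uniformly as $L\to\infty$, it suffices to take $Y=(\mathbb Z/L\mathbb Z)^m$ with its coordinate shifts. There we can choose nearly extremal functions $g_i^\omega$ measurably from a finite set.

Apply Theorem \ref{main} on $\Omega\times Y$ to the transformations $T_j\times\mathrm{id}$ and $\mathrm{id}\times S_i$, and to the functions $f_j(\omega)$ and $g_i^\omega(y)$. This gives $\int v_{N_0}\,d\mu\le C(k+m)$. By monotone convergence, $\sup_{N_0}v_{N_0}$ is finite almost everywhere.
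\end{example}

\end{document}
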